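\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[margin=3cm]{geometry}

\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sph}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,d}
\newcommand{\Po}{\mathring P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The optimal first gap for minimal submanifolds in spheres]
{The optimal first gap for minimal submanifolds in spheres}
\author{Claude}
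\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C24, 53C40, 53C42}
\keywords{Minimal submanifold, higher codimension, Simons identity, pinching constant,
Clifford hypersurface, integral inequality, matrix inequality}

\begin{document}

\begin{abstract}
Let $f:M^n\looparrowright\Sph^{n+q}(1)$ be a closed, connected minimal immersion of
arbitrary codimension, and let $S$ be the squared length of its second fundamental form.
If $n\ge6$ and
\[
 S\le n,
\]
we prove that $f$ is totally geodesic or covers a minimal Clifford hypersurface of a great
sphere $\Sph^{n+1}$. Hence, for $n\ge6$, the optimal constant in Simons' pinching theorem
is $n$ in every codimension. The classical bound of Li--Li and Chen--Xu is $2n/3$.
The theorem follows from a sharp integral inequality whose constants do not involve $q$.
For $n=3,4,5$ the same inequality shows that a non-totally-geodesic immersion has
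$\max_M S\ge 15/7$, $36/11$, $700/153$, respectively. The optimal constant in these three
dimensions is not determined here.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:M^n\looparrowright\Sph^{n+q}(1)$ be a minimal immersion of a closed, connected
manifold, $n\ge2$. Denote its second fundamental form by $h$, and write
\[
 S=|h|^2,\qquad S_*=\max_M S.
\]
By the Gauss equation, the scalar curvature of $M$ is $n(n-1)-S$. Apart from the great
spheres, the simplest examples are the Clifford hypersurfaces
\[
 \mathcal C_{k,n-k}=\Sph^k\Bigl(\sqrt{k/n}\Bigr)\times\Sph^{n-k}\Bigl(\sqrt{(n-k)/n}\Bigr)
 \subset\Sph^{n+1}(1),\qquad 1\le k\le n-1,
\]
on which $S\equiv n$.

Simons discovered that $S$ cannot be uniformly small without vanishing. Chern, do Carmo
and Kobayashi identified the borderline cases, as did Lawson in codimension one.

\begin{theorem}[Simons \cite{Simons}, Chern--do Carmo--Kobayashi \cite{CDK}, Lawson \cite{Lawson}]
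\label{thm:Simons}
If $S\le n/(2-1/q)$, then $f$ is totally geodesic, or it covers a Clifford hypersurface,
or it covers the Veronese surface in $\Sph^4$.
\end{theorem}

This constant is optimal when $q=1$, but it decreases to $n/2$ as $q$ grows. The loss was
partly recovered by means of a sharp matrix inequality.

\begin{theorem}[Li--Li \cite{LiLi}, Chen--Xu \cite{ChenXu}]\label{thm:LiLi}
If $S\le 2n/3$, then $f$ is totally geodesic, or $n=2$ and $f$ covers the Veronese
surface in a great sphere $\Sph^4$.
\end{theorem}

Thus $2n/3$ is optimal for surfaces. For $n\ge3$ it is not attained, and the following
question has been left open since \cite{Simons,CDK}.

\begin{problem}[The optimal first gap]\label{prob}
Let $n\ge3$. Does every closed, non-totally-geodesic minimal immersion
$M^n\looparrowright\Sph^{n+q}(1)$ satisfy $S_*\ge n$, whatever the codimension?
\end{problem}

The level $n$ has been reached under stronger hypotheses. Ejiri \cite{Ejiri} proved
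rigidity for $n\ge4$ when $\operatorname{Ric}\ge n-2$, a condition whose trace is $S\le n$.
Lu \cite{Lu} proved rigidity when $S+\lambda_2\le n$, where $\lambda_2$ is the second
largest eigenvalue of the Gram matrix of the shape operators. Under a hypothesis on $S$
alone, the best result known to us is the recent theorem of Li and Zhao \cite{LiZhao}:
for $n\ge3$, a non-totally-geodesic immersion satisfies
\begin{equation}\label{eq:LiZhao}
 S_*\ge\frac{2n}{3}+\frac1{787500}.
\end{equation}

Our main theorem solves Problem~\ref{prob} in all dimensions $n\ge6$, together with the
equality case.

\begin{theorem}\label{thm:main}
Let $n\ge6$ and $q\ge1$, and let $f:M^n\looparrowright\Sph^{n+q}(1)$ be a closed, connected
minimal immersion with $S\le n$. Then one of the following holds.
\begin{enumerate}
\item $S\equiv0$, and $f$ is totally geodesic.
\item $S\equiv n$, and $f$ is a Riemannian covering of a Clifford hypersurface
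$\mathcal C_{k,n-k}$ in a great sphere $\Sph^{n+1}\subset\Sph^{n+q}$.
\end{enumerate}
\end{theorem}

\begin{remark}
In intrinsic terms, for $n\ge6$ the great spheres and the Clifford hypersurfaces are the
only closed minimal submanifolds with scalar curvature at least $n(n-2)$. Some restriction
on $n$ is necessary for this list to be complete. The Veronese surface has $S=4/3<2$, and
the standard minimal embedding $\mathbb{CP}^2\to\Sph^7$ has $n=4$ and $S\equiv4$.
\end{remark}

Theorem~\ref{thm:main} comes from an integral inequality that needs no pinching assumption.
Let $A_1,\ldots,A_q$ be the shape operators in an orthonormal normal frame, and put
\[
 P=\sum_\alpha A_\alpha^2,\qquad
 \Po=P-\frac Sn I,\qquad
 \Gamma=\sum_{\alpha,\beta}\Bigl(|A_\alpha|^2|A_\beta|^2-\ip{A_\alpha}{A_\beta}^2\Bigr).
\]
Then $-\Po$ is the trace-free Ricci tensor of $M$. The function $\Gamma$ is nonnegative, and
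it vanishes exactly where all shape operators are multiples of a single one. Define
\begin{equation}\label{eq:constants}
 (c_n,\theta_n)=
 \begin{cases}
 \Bigl(4,\ \dfrac{n-6}{2n}\Bigr),&2\le n\le6,\\[3mm]
 \Bigl(\dfrac{2(n+2)}{n-2},\ \dfrac{2(n-6)}{n(n+2)}\Bigr),&n\ge6.
 \end{cases}
\end{equation}

\begin{theorem}\label{thm:integral}
Every closed minimal immersion $M^n\looparrowright\Sph^{n+q}(1)$, $n\ge2$, $q\ge1$, satisfies
\begin{equation}\label{eq:integral}
 \int_M(S-n)\bigl(S^2+c_n|\Po|^2\bigr)\dd V
 \ge\theta_n\int_MS\,\Gamma\dd V+\frac19\int_MS|\nabla h|^2\dd V.
\end{equation}
\end{theorem}

Equality holds for every Clifford hypersurface. When $\theta_n\ge0$, the inequality also
bounds the excess of $S_*$ over $n$ from below.

\begin{corollary}\label{cor:excess}
If $n\ge6$ and $f$ is not totally geodesic, then
\[
 S_*\ge n+\frac{\int_MS\bigl(9\theta_n\Gamma+|\nabla h|^2\bigr)\dd V}{45\int_MS^2\dd V}.
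\]
\end{corollary}

For $n\le5$ the coefficient $\theta_n$ is negative, and we obtain a weaker statement.

\begin{corollary}\label{cor:low}
Let $2\le n\le5$ and $r=\min\{q,\frac12n(n+1)-1\}$. If $f$ is not totally geodesic, then
\[
 S_*\ge\frac{2n^2r}{2nr+(6-n)(r-1)}.
\]
In particular, in every codimension, $S_*$ is at least $\frac43$, $\frac{15}7$,
$\frac{36}{11}$, $\frac{700}{153}$ for $n=2,3,4,5$, respectively.
\end{corollary}

\begin{remark}
The table compares the codimension-free lower bounds for $S_*$. Its last column is the
value on the Clifford hypersurfaces, which no lower bound can exceed.
\[
\begin{array}{c|c|c|c}
 n&\text{bound \eqref{eq:LiZhao}}&\text{this paper}&\text{Clifford}\\ \hline
 3&2.000001\ldots&2.142857\ldots&3\\
 4&2.666667\ldots&3.272727\ldots&4\\
 5&3.333334\ldots&4.575163\ldots&5\\
 n\ge6&2n/3+1/787500&n&n
\end{array}
\]
So \eqref{eq:LiZhao} is improved for every $n\ge3$, and for $n=2$ we recover the sharp
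value $4/3$. We do not settle Problem~\ref{prob} for $n=3,4,5$.
Remark~\ref{rem:limit} exhibits an obstruction to our method for $n=3,4$.
\end{remark}

The strategy has a parallel in the work of Ge and Li \cite{GeLi} on the volume gap. They keep
the nonnegative remainder that the classical monotonicity argument throws away, and they
bound it from below independently of the codimension. That independence rests on
a Peng--Terng type estimate for contractions of $h$ with $\nabla h$, proved by
diagonalizing one shape operator at a time and then summing over the normal index; see
\cite[Lemma~3.4]{GeLi}, where it is credited to Ge, Li and Zhang. We work
with the Simons identity, whose discarded remainder is $|\nabla h|^2$. The constant $2n/3$
is dictated by pairs of anticommuting shape operators supported on a $2$-plane. For
$n\ge3$ such a pair has $\Po\ne0$, and the curvature of the ambient sphere prevents this
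anisotropy from being parallel. The remainder must therefore be large on average.

The proof has three ingredients. The first is an exact identity that writes the left side
of \eqref{eq:integral} as the integral of a gradient remainder and an algebraic remainder.
It combines the Simons identity with the standard commutation formula for symmetric
$2$-tensors (cf.\ Berger--Ebin \cite{BergerEbin}), applied to $P$. For hypersurfaces it is
closely related to the integral formula of Peng and Terng \cite{PengTerng}. The second is
a codimension-free lower bound for the gradient remainder. The third is a matrix inequality of
degree six. Its proof starts from the estimate of commutators by $\tr(A_\alpha^2A_\beta^2)$
that is familiar from Ricci pinching \cite{Ejiri}, but retains the anticommutators.
It also uses the projection of $A^2$ orthogonal to $I$ and $A$, a standard device in work on
the Chern conjecture for hypersurfaces.

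Section~\ref{sec:prelim} fixes the notation and derives the exact identity. The two
remainders are estimated in Sections~\ref{sec:gradient} and~\ref{sec:algebra}.
Section~\ref{sec:proofs} contains the proofs of the results stated above, and
Appendix~\ref{sec:constants} discusses the choice of constants.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and the Simons identity}
We work in local orthonormal frames $\{e_i\}_{i=1}^n$ and $\{\nu_\alpha\}_{\alpha=1}^q$ of
the tangent and normal bundles, with $A_\alpha=(h^\alpha_{ij})$. For matrices,
$\ip AB=\tr(AB^T)$ and $[A,B]=AB-BA$. The squared norm of any tensor is the sum of the
squares of all its components. No orientability is needed, since we integrate against the
Riemannian measure.

The components $h^\alpha_{ijk}$ of $\nabla h$ are symmetric in $i,j,k$ by the Codazzi
equation. Minimality gives
\begin{equation}\label{eq:traces}
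 \sum_ih^\alpha_{ii}=0,\qquad\sum_ih^\alpha_{iik}=0.
\end{equation}
Our sign convention makes $K_{ij}=R_{ijij}$ the sectional curvature for $i\ne j$, so that
\begin{equation}\label{eq:Gauss}
 K_{ij}=1+\sum_\alpha\bigl(h^\alpha_{ii}h^\alpha_{jj}-(h^\alpha_{ij})^2\bigr).
\end{equation}
For a $2$-tensor $P$ the Ricci identity reads
\begin{equation}\label{eq:Ricci}
 P_{ij,kl}-P_{ij,lk}=\sum_m\bigl(P_{mj}R_{mikl}+P_{im}R_{mjkl}\bigr).
\end{equation}
The Simons identity \cite{Simons,CDK} is
\begin{equation}\label{eq:Simons}
 \frac12\Delta S=|\nabla h|^2+nS-R_1,\qquad
 R_1=\sum_{\alpha,\beta}\ip{A_\alpha}{A_\beta}^2+\sum_{\alpha,\beta}|[A_\alpha,A_\beta]|^2,
\end{equation}
where both sums run over ordered pairs. Set
\[
 v=\frac12\nabla S,\qquad v_k=\sum_{\alpha,i,j}h^\alpha_{ij}h^\alpha_{ijk}.
\]
Multiplying \eqref{eq:Simons} by $S$ and integrating by parts, we get
\begin{equation}\label{eq:weighted}
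 \int_M\bigl(SR_1-nS^2\bigr)\dd V=\int_M\bigl(S|\nabla h|^2+2|v|^2\bigr)\dd V.
\end{equation}

\subsection{The tensor $P$ and the exact identity}
The derivative of $P$ is expressed through the $3$-tensor
\[
 Y_{ijk}=\sum_{\alpha,l}h^\alpha_{ijl}h^\alpha_{lk},
\]
which is symmetric in $i,j$. We split it as $Y=U+W$, where
\[
 U_{ijk}=\frac13\bigl(Y_{ijk}+Y_{jki}+Y_{kij}\bigr)
\]
is totally symmetric and $W$ satisfies
\begin{equation}\label{eq:mixed}
 W_{ijk}=W_{jik},\qquad W_{ijk}+W_{jki}+W_{kij}=0.
\end{equation}
By \eqref{eq:mixed}, $W$ is orthogonal to every totally symmetric tensor.

\begin{lemma}\label{lem:derivative}
One has
\[
 \sum_jP_{ij,j}=v_i,\qquad \sum_iU_{iik}=\frac23v_k,\qquad
 \sum_{i,j,k}P_{ij,k}P_{ik,j}=4|U|^2-\frac12|W|^2.
\]
\end{lemma}

\begin{proof}
From \eqref{eq:traces} and the definition of $v$,
\[
 \sum_iY_{iik}=0,\qquad\sum_iY_{iki}=\sum_iY_{kii}=v_k.
\]
This gives the second formula. Differentiating $P_{ij}=\sum_{\alpha,l}h^\alpha_{il}h^\alpha_{lj}$
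yields
\[
 P_{ij,k}=Y_{kij}+Y_{jki}=3U_{ijk}-Y_{ijk}=2U_{ijk}-W_{ijk},
\]
and the first of these expressions gives the first formula. Now multiply the cyclic relation in
\eqref{eq:mixed} by $W_{ijk}$ and sum. Using the symmetry in the first two indices, we find
\[
 |W|^2+2\sum_{i,j,k}W_{ijk}W_{ikj}=0.
\]
The third formula follows because $W$ is orthogonal to $U$.
\end{proof}

For symmetric matrices $X$ and $A$, define
\begin{equation}\label{eq:delta}
 \delta(X,A)=|X|^2|A|^2-\ip XA^2-\frac12|[X,A]|^2,
 \qquad\text{and put}\qquad
 \mathcal D=\sum_\alpha\delta(\Po,A_\alpha).
\end{equation}

\begin{lemma}\label{lem:commutation}
Every closed minimal immersion satisfies
\begin{equation}\label{eq:commutation}
 \int_M\bigl((n-S)|\Po|^2+\mathcal D\bigr)\dd V
 =\int_M\Bigl(|v|^2-4|U|^2+\frac12|W|^2\Bigr)\dd V.
\end{equation}
\end{lemma}

\begin{proof}
Consider the vector field $Z_k=\sum_{i,j}(P_{ij}P_{ik,j}-P_{ik}P_{ij,j})$. Its divergence is
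\[
 \dv Z=\sum_{i,j,k}P_{ij,k}P_{ik,j}-|v|^2+\sum_{i,j,k}P_{ij}\bigl(P_{ik,jk}-P_{ik,kj}\bigr).
\]
At a given point choose the frame so that $P_{ij}=p_i\delta_{ij}$. By \eqref{eq:Ricci}, the
last sum equals
\[
 \sum_{i\ne k}K_{ik}\bigl(p_i^2-p_ip_k\bigr)=\sum_{i<k}K_{ik}(p_i-p_k)^2.
\]
We insert \eqref{eq:Gauss} and evaluate the three resulting terms:
\begin{align*}
 \sum_{i<k}(p_i-p_k)^2&=n|\Po|^2,\\
 \sum_{i<k}h^\alpha_{ii}h^\alpha_{kk}(p_i-p_k)^2
 &=-\Bigl(\sum_ip_ih^\alpha_{ii}\Bigr)^2=-\ip{\Po}{A_\alpha}^2,\\
 \sum_{i<k}(h^\alpha_{ik})^2(p_i-p_k)^2&=\frac12|[\Po,A_\alpha]|^2.
\end{align*}
The second line uses $\tr A_\alpha=0$. Since $\sum_\alpha|A_\alpha|^2=S$, it follows that
\[
 \sum_{i<k}K_{ik}(p_i-p_k)^2=(n-S)|\Po|^2+\mathcal D.
\]
The lemma now follows from $\int_M\dv Z\dd V=0$ and Lemma~\ref{lem:derivative}.
\end{proof}

\begin{proposition}\label{prop:exact}
For every real number $c$,
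\begin{equation}\label{eq:exact}
 \int_M(S-n)\bigl(S^2+c|\Po|^2\bigr)\dd V=\int_M\mathcal R_c\dd V+\int_M\mathcal E_c\dd V,
\end{equation}
where the gradient remainder and the algebraic remainder are
\begin{align*}
 \mathcal R_c&=S|\nabla h|^2-\frac c2|W|^2+4c|U|^2-(c-2)|v|^2,\\
 \mathcal E_c&=S^3-SR_1+c\,\mathcal D.
\end{align*}
\end{proposition}

\begin{proof}
Subtract $c$ times \eqref{eq:commutation} from \eqref{eq:weighted}. The integrand on the right
becomes $\mathcal R_c$. The integrand on the left becomes
\[
 SR_1-nS^2-c(n-S)|\Po|^2-c\,\mathcal D=(S-n)\bigl(S^2+c|\Po|^2\bigr)-\mathcal E_c.\qedhere
\]
\end{proof}

\section{A codimension-free gradient estimate}\label{sec:gradient}

The tensor $W$ is a sum over the normal index, so $|W|^2$ couples different shape operators,
and these cannot be diagonalized simultaneously. We remove the coupling by duality. For a
symmetric matrix $A$ and a tensor $W$ satisfying \eqref{eq:mixed}, let
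\[
 (A*W)_{ijk}=\frac13\sum_l\bigl(W_{ijl}A_{lk}+W_{jkl}A_{li}+W_{kil}A_{lj}\bigr).
\]
This is the total symmetrization of $\sum_lW_{ijl}A_{lk}$. The next lemma involves a single
matrix, and its proof resembles that of \cite[Lemma~3.4]{GeLi}.

\begin{lemma}\label{lem:one}
If $A$ is symmetric and $W$ satisfies \eqref{eq:mixed}, then
\[
 |A*W|^2\le\frac49|A|^2|W|^2.
\]
\end{lemma}

\begin{proof}
The statement is invariant under orthogonal changes of basis, so let
$A=\operatorname{diag}(\lambda_1,\ldots,\lambda_n)$. Fix $i,j,k$ and put
$m=(\lambda_i+\lambda_j+\lambda_k)/3$. By the cyclic relation in \eqref{eq:mixed},
\[
 3(A*W)_{ijk}=(\lambda_k-m)W_{ijk}+(\lambda_i-m)W_{jki}+(\lambda_j-m)W_{kij}.
\]
Let $\rho=(\lambda_i-m)^2+(\lambda_j-m)^2+(\lambda_k-m)^2$. For three distinct indices,
$\rho\le\lambda_i^2+\lambda_j^2+\lambda_k^2\le|A|^2$. For $i=j\ne k$, and likewise for its
permutations,
\[
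 \rho=\frac23(\lambda_i-\lambda_k)^2\le\frac43|A|^2.
\]
For three equal indices, $\rho=0$. In all cases the Cauchy--Schwarz inequality gives
\[
 9(A*W)_{ijk}^2\le\frac43|A|^2\bigl(W_{ijk}^2+W_{jki}^2+W_{kij}^2\bigr).
\]
Summing over $i,j,k$, we obtain $9|A*W|^2\le4|A|^2|W|^2$.
\end{proof}

\begin{lemma}\label{lem:UW}
At every point of $M$,
\[
 |W|^2\le\frac49S|\nabla h|^2,\qquad|U|^2\ge\frac4{3(n+2)}|v|^2.
\]
\end{lemma}

\begin{proof}
Since $W$ is orthogonal to $U$ and $h^\alpha_{ijl}$ is totally symmetric,
\[
 |W|^2=\ip YW=\sum_{\alpha,i,j,l}h^\alpha_{ijl}\sum_kW_{ijk}h^\alpha_{kl}
 =\sum_{\alpha,i,j,l}h^\alpha_{ijl}(A_\alpha*W)_{ijl}.
\]
Applying Lemma~\ref{lem:one} to each $A_\alpha$ separately, we get
\[
 |W|^4\le|\nabla h|^2\sum_\alpha|A_\alpha*W|^2\le\frac49S|\nabla h|^2|W|^2.
\]
This proves the first inequality.

For the second, let $E_{ijk}=\delta_{ij}v_k+\delta_{jk}v_i+\delta_{ki}v_j$. Then
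$|E|^2=3(n+2)|v|^2$, and $\ip UE=2|v|^2$ by Lemma~\ref{lem:derivative}. Hence
$4|v|^4\le3(n+2)|v|^2|U|^2$.
\end{proof}

\begin{proposition}\label{prop:gradient}
If $c>0$ and $c(3n-10)\le6(n+2)$, then
\[
 \mathcal R_c\ge\Bigl(1-\frac{2c}9\Bigr)S|\nabla h|^2.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:UW}, we have $\frac c2|W|^2\le\frac{2c}9S|\nabla h|^2$ and
\[
 4c|U|^2-(c-2)|v|^2\ge\frac{6(n+2)-c(3n-10)}{3(n+2)}\,|v|^2\ge0.\qedhere
\]
\end{proof}

\section{The algebraic remainder}\label{sec:algebra}

This section uses only linear algebra. The quantities $S$, $P$, $\Gamma$, $R_1$, $\mathcal D$ and
$\mathcal E_c$ make sense for any finite family of trace-free symmetric $n\times n$ matrices
$A_\alpha$. They are unchanged by orthogonal transformations of the index $\alpha$.

\subsection{Estimates for one matrix}
For a trace-free symmetric matrix $B$ with $|B|=1$, define
\[
 t(B)=\tr B^3,\qquad Q(B)=B^2-t(B)B-\frac1nI,\qquad e(B)=\frac{1+t(B)^2}2-\tr B^4.
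\]
We omit the argument $B$ when it is clear. The matrix $Q$ is orthogonal to $I$ and to $B$.
Therefore
\begin{equation}\label{eq:Q}
 |Q|^2=\ip Q{B^2}=\tr B^4-t^2-\frac1n,
 \qquad
 |Q|^2+\frac{t^2}2=\frac{n-2}{2n}-e.
\end{equation}

\begin{lemma}\label{lem:power}
One has $e(B)\ge0$. If $n\ge3$, then $e(B)$ and $Q(B)$ do not both vanish.
\end{lemma}

\begin{proof}
Let $b_1,\ldots,b_n$ be the eigenvalues of $B$. Since $\sum_ib_i^2=1$,
\begin{align*}
 2e&=\Bigl(\sum_ib_i^2\Bigr)^3+\Bigl(\sum_ib_i^3\Bigr)^2
 -2\Bigl(\sum_ib_i^2\Bigr)\Bigl(\sum_ib_i^4\Bigr)\\
 &=\sum_{i<j}b_i^2b_j^2(b_i+b_j)^2+6\sum_{i<j<k}b_i^2b_j^2b_k^2\ge0.
\end{align*}
If $e=0$, at most two eigenvalues are nonzero. As $\tr B=0$ and $|B|=1$, they are
$\pm1/\sqrt2$. Then $t=0$, and \eqref{eq:Q} gives $|Q|^2=(n-2)/(2n)$, which is positive for
$n\ge3$.
\end{proof}

The next lemma refines the commutator inequality of \cite[Lemma~1]{CDK}.

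\begin{lemma}\label{lem:delta}
For every symmetric matrix $X$ and every $c>0$,
\[
 4\ip X{Q(B)}\le c\,\delta(X,B)+\frac4c|Q(B)|^2.
\]
\end{lemma}

\begin{proof}
Take $B=\operatorname{diag}(b_1,\ldots,b_n)$, and let $X'$ be the diagonal part of $X$. For
$i\ne j$ we have $(b_i-b_j)^2\le2$, so
\[
 \frac12|[X,B]|^2=\frac12\sum_{i\ne j}(b_i-b_j)^2X_{ij}^2\le|X|^2-|X'|^2.
\]
Put $X''=X'-\ip{X'}BB$. Since $\ip XB=\ip{X'}B$, it follows that
\[
 \delta(X,B)\ge|X'|^2-\ip{X'}B^2=|X''|^2.
\]
The matrix $Q$ is diagonal and orthogonal to $B$, so $\ip XQ=\ip{X''}Q$. Finally,
$4\ip{X''}Q\le c|X''|^2+\frac4c|Q|^2$.
\end{proof}

\subsection{A matrix inequality of degree six}
Set
\begin{equation}\label{eq:theta}
 \theta(n,c)=1-\frac4n-\frac{2(n-2)}{cn}.
\end{equation}

\begin{proposition}\label{prop:algebra}
Let $1<c\le4$. Every finite family of trace-free symmetric $n\times n$ matrices satisfies
\begin{equation}\label{eq:algebra}
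 \mathcal E_c\ge\theta(n,c)\,S\,\Gamma.
\end{equation}
If $n\ge3$ and equality holds, then $\Gamma=0$.
\end{proposition}

\begin{proof}
There is nothing to prove if $S=0$. Both sides are homogeneous of degree six, so assume $S=1$.
After diagonalizing the Gram matrix $(\ip{A_\alpha}{A_\beta})$ and discarding zero matrices,
we may write
\[
 A_\alpha=\sqrt{\sigma_\alpha}\,B_\alpha,\qquad
 \ip{B_\alpha}{B_\beta}=\delta_{\alpha\beta},\qquad
 \sigma_\alpha>0,\qquad\sum_\alpha\sigma_\alpha=1.
\]
Then
\[
 P=\sum_\alpha\sigma_\alpha B_\alpha^2,\qquad
 \Gamma=\sum_\alpha\sigma_\alpha(1-\sigma_\alpha),\qquad
 \mathcal D=\sum_\alpha\sigma_\alpha\,\delta(\Po,B_\alpha),
\]
and
\begin{equation}\label{eq:R1}
 R_1-1=\sum_{\alpha\ne\beta}\sigma_\alpha\sigma_\beta\bigl(|[B_\alpha,B_\beta]|^2-1\bigr).
\end{equation}
Abbreviate $t_\alpha=t(B_\alpha)$, $Q_\alpha=Q(B_\alpha)$, $e_\alpha=e(B_\alpha)$, and put
$\mu_{\alpha\beta}=\tr(B_\alpha B_\beta^2)$.

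\smallskip
\emph{Step 1: the anticommutators.}
For $\alpha\ne\beta$ let $N=B_\alpha B_\beta+B_\beta B_\alpha$. Expanding the norms shows that
\[
 |[B_\alpha,B_\beta]|^2+|N|^2=4\ip{B_\alpha^2}{B_\beta^2}.
\]
We have $\ip N{B_\beta}=2\mu_{\alpha\beta}$ and $\ip N{B_\alpha}=2\mu_{\beta\alpha}$. Since
$B_\alpha$ and $B_\beta$ are orthonormal, Bessel's inequality gives
\[
 |N|^2\ge4\mu_{\alpha\beta}^2+4\mu_{\beta\alpha}^2.
\]
The sum in \eqref{eq:R1} runs over ordered pairs, so these two terms contribute equally to it.
Hence
\begin{equation}\label{eq:step1}
 R_1-1\le\sum_{\alpha\ne\beta}\sigma_\alpha\sigma_\beta
 \Bigl(4\ip{B_\alpha^2}{B_\beta^2}-8\mu_{\alpha\beta}^2-1\Bigr).
\end{equation}

\smallskip
\emph{Step 2: summation over $\beta$.}
By the definition of $Q_\alpha$,
\[
 \ip{B_\alpha^2}{B_\beta^2}=\ip{Q_\alpha}{B_\beta^2}+t_\alpha\mu_{\alpha\beta}+\frac1n.
\]
For all real $t$ and $\mu$ we have $4t\mu-8\mu^2\le t^2/2$. Moreover, $\tr Q_\alpha=0$ and
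\eqref{eq:Q} give
\[
 \sum_{\beta:\,\beta\ne\alpha}\sigma_\beta\ip{Q_\alpha}{B_\beta^2}
 =\ip{Q_\alpha}{P}-\sigma_\alpha\ip{Q_\alpha}{B_\alpha^2}
 =\ip{Q_\alpha}{\Po}-\sigma_\alpha|Q_\alpha|^2.
\]
Substituting into \eqref{eq:step1}, we obtain
\[
 R_1-1\le\sum_\alpha\sigma_\alpha\Bigl[4\ip{Q_\alpha}{\Po}-4\sigma_\alpha|Q_\alpha|^2
 +(1-\sigma_\alpha)\Bigl(\frac{t_\alpha^2}2+\frac4n-1\Bigr)\Bigr].
\]

\smallskip
\emph{Step 3: absorption into $\mathcal D$.}
Apply Lemma~\ref{lem:delta} with $X=\Po$ and $B=B_\alpha$, and use
\[
 \frac4c-4\sigma_\alpha=\frac4c(1-\sigma_\alpha)-\Bigl(4-\frac4c\Bigr)\sigma_\alpha.
\]
The result is
\[
 R_1-1-c\,\mathcal D\le\sum_\alpha\sigma_\alpha\Bigl[
 (1-\sigma_\alpha)\Bigl(\frac4c|Q_\alpha|^2+\frac{t_\alpha^2}2+\frac4n-1\Bigr)
 -\Bigl(4-\frac4c\Bigr)\sigma_\alpha|Q_\alpha|^2\Bigr].
\]
Since $c\le4$, the second identity in \eqref{eq:Q} yields
\[
 \frac4c|Q_\alpha|^2+\frac{t_\alpha^2}2+\frac4n-1
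 \le\frac4c\Bigl(\frac{n-2}{2n}-e_\alpha\Bigr)+\frac4n-1
 =-\theta(n,c)-\frac4ce_\alpha.
\]
As $\mathcal E_c=1-R_1+c\,\mathcal D$, we conclude that
\begin{equation}\label{eq:remainder}
 \mathcal E_c\ge\theta(n,c)\,\Gamma
 +\frac4c\sum_\alpha\sigma_\alpha(1-\sigma_\alpha)e_\alpha
 +\Bigl(4-\frac4c\Bigr)\sum_\alpha\sigma_\alpha^2|Q_\alpha|^2.
\end{equation}
Both sums are nonnegative by Lemma~\ref{lem:power}, and their coefficients are positive because
$c>1$. This proves \eqref{eq:algebra}.

If equality holds in \eqref{eq:algebra}, then \eqref{eq:remainder} forces $Q_\alpha=0$ and
$(1-\sigma_\alpha)e_\alpha=0$ for every $\alpha$. For $n\ge3$, Lemma~\ref{lem:power} then gives
$e_\alpha>0$. Hence $\sigma_\alpha=1$, the family consists of one matrix, and $\Gamma=0$.
\end{proof}

\section{The optimal pinching constant}\label{sec:proofs}

By Proposition~\ref{prop:constants} below, $c=c_n$ is admissible in both
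Proposition~\ref{prop:gradient} and Proposition~\ref{prop:algebra}, and $\theta(n,c_n)=\theta_n$.
Since $c_n\le4$, the following inequalities hold at every point of $M$:
\begin{equation}\label{eq:both}
 \mathcal R_{c_n}\ge\frac19S|\nabla h|^2,\qquad\mathcal E_{c_n}\ge\theta_nS\,\Gamma.
\end{equation}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:integral}}]
Insert \eqref{eq:both} into the identity \eqref{eq:exact} with $c=c_n$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Take $c=c_n$ in \eqref{eq:exact}. The integrand on the left is nonpositive because $S\le n$.
Both integrands on the right are nonnegative by \eqref{eq:both}, because $\theta_n\ge0$ for
$n\ge6$. All three are continuous, so they vanish identically. In particular
$(S-n)S^2\equiv0$. Since $M$ is connected, either $S\equiv0$ or $S\equiv n$.

Suppose that $S\equiv n$. From $\mathcal R_{c_n}=0$ we get $\nabla h=0$. From
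\[
 0=\mathcal E_{c_n}\ge\theta_nS\,\Gamma\ge0
\]
we see that equality holds in Proposition~\ref{prop:algebra}, so $\Gamma\equiv0$. Thus the
values of $h$ span a line subbundle of the normal bundle. Locally $h=A\otimes\nu$, where
$\nu$ is a smooth unit normal field and $A\ne0$. The equation $\nabla h=0$ reads
\[
 (\nabla_\xi A)\otimes\nu+A\otimes\nabla^\perp_\xi\nu=0\qquad\text{for all }\xi\in TM.
\]
As $\nabla^\perp_\xi\nu$ is orthogonal to $\nu$, it follows that $\nabla^\perp\nu=0$.

Now consider the $(n+2)$-dimensional subspace
\[
 \R f(x)\oplus df(T_xM)\oplus\R\nu(x)\subset\R^{n+q+1}.
\]
By the Gauss and Weingarten formulas, the Euclidean derivatives of $f$, $df(e_i)$ and $\nu$
lie in this subspace. It is therefore independent of $x$. (This is the usual reduction of
codimension \cite{Erbacher}.) Hence $f$ is a minimal immersion into a great sphere
$\Sph^{n+1}$ with $S\equiv n$. By the case $q=1$ of Theorem~\ref{thm:Simons}, $f$ covers a
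Clifford hypersurface.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:excess}}]
Theorem~\ref{thm:main} gives $S_*\ge n$. Since $P$ is positive semidefinite with trace $S$, we
have $|\Po|^2\le|P|^2\le S^2$. Together with $c_n\le4$, this gives
\[
 (S-n)\bigl(S^2+c_n|\Po|^2\bigr)\le(S_*-n)\bigl(S^2+c_n|\Po|^2\bigr)\le5(S_*-n)S^2.
\]
Integrate and apply Theorem~\ref{thm:integral}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:low}}]
The trace-free symmetric matrices form a space of dimension $\frac12n(n+1)-1$. Hence the Gram
matrix $(\ip{A_\alpha}{A_\beta})$ has rank at most $r$. Its trace is $S$, so its squared norm is
at least $S^2/r$. Therefore $\Gamma\le(1-1/r)S^2$, and
\[
 \theta_nS\,\Gamma\ge-\eta S^3,\qquad\eta=\frac{(6-n)(r-1)}{2nr}\ge0.
\]
Suppose that $S_*<n/(1+\eta)$. Then $S<n$, so $(S-n)|\Po|^2\le0$, and
Theorem~\ref{thm:integral} implies
\[
 \int_MS^2\bigl((1+\eta)S-n\bigr)\dd V\ge0.
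\]
The second factor is negative everywhere, so $S\equiv0$, contrary to the hypothesis. Thus
$S_*\ge n/(1+\eta)$, which is the stated bound. This bound decreases in $r$. The largest possible
values $r=2,5,9,14$ for $n=2,3,4,5$ give the four listed numbers.
\end{proof}

\appendix
\section{The choice of constants}\label{sec:constants}

\begin{proposition}\label{prop:constants}
For every $n\ge2$, the constants in \eqref{eq:constants} satisfy
\[
 2<c_n\le4,\qquad c_n(3n-10)\le6(n+2),\qquad\theta(n,c_n)=\theta_n.
\]
\end{proposition}

\begin{proof}
If $n\le6$, then $c_n=4$. The second inequality reduces to $6n\le52$, and \eqref{eq:theta} gives
\[
 \theta(n,4)=\frac{n-4}n-\frac{n-2}{2n}=\frac{n-6}{2n}.
\]
If $n\ge6$, then $c_n=2+8/(n-2)$ lies in $(2,4]$. The second inequality reduces to
$3n-10\le3(n-2)$, and
\[
 \theta(n,c_n)=\frac{n-4}n-\frac{(n-2)^2}{n(n+2)}=\frac{2(n-6)}{n(n+2)}.\qedhere
\]
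\end{proof}

\begin{remark}\label{rem:limit}
Proposition~\ref{prop:gradient} guarantees $\mathcal R_c\ge0$ only for $c\le9/2$. In dimensions
$3$ and $4$, no such $c$ makes $\mathcal E_c$ nonnegative for all families of matrices. To see this,
let $E_{ij}$ be the matrix units and take
\[
 A_1=\operatorname{diag}(n-1,-1,\ldots,-1),\qquad A_2=\epsilon(E_{12}+E_{21}).
\]
Then $\Po=(n-2)A_1+O(\epsilon^2)$, and direct computation gives
\[
 S=n(n-1)+2\epsilon^2,\qquad R_1-S^2=4n\epsilon^2,\qquad
 \mathcal D=n(n-2)^3\epsilon^2+O(\epsilon^4).
\]
Hence $\mathcal E_c\ge0$ for all small $\epsilon$ requires
\[
 c\ge\frac{4n(n-1)}{(n-2)^3},
\]
that is, $c\ge24$ for $n=3$ and $c\ge6$ for $n=4$. This example is purely algebraic. It limits the
present argument, and it is not a counterexample to Problem~\ref{prob}.
\end{remark}

\end{document}
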